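\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\Gr}{\mathbf{Gr}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
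\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\RInd}{RInd}
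\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\im}{im}

\title[Flag supervarieties and perverse sheaves]{Cohomology of flag supervarieties and\\ perverse sheaves on determinantal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Borel--Weil--Bott theorem for the general linear supergroup in which the answer is topological. We identify the derived category of the principal block of $\GL(k|k)$ with a category of $\GL_k$-equivariant constructible complexes on spaces of matrices, in such a way that coherent cohomology on a flag supervariety becomes, as a functor, averaging from a Levi subgroup of $\GL_k$. From this we determine the cohomology of every irreducible homogeneous bundle on every flag supervariety of $\GL(m|n)$, as an object of the derived category. The result explains the singular cohomology that Sam and Snowden found in the coherent cohomology of super Grassmannians.
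\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{SS1,SS2}, Sam and Snowden computed the coherent cohomology of the structure sheaf on super Grassmannians and on periplectic Grassmannians. Both answers have two factors: the singular cohomology of an ordinary Grassmannian, and the syzygies of a determinantal variety. They asked why topology should appear at all, and they suggested that many other homogeneous bundles ought to be within reach. In this article we show that, for the general linear supergroup, Borel--Weil--Bott theory as a whole has a topological description.

The problem is to describe $\rH^*(\bG/\bP,\mathcal{V})$ as a representation of $\bG$ when $\mathcal{V}$ is an irreducible homogeneous bundle. Penkov \cite{penkov} solved it for typical weights. For atypical weights, composition factors were computed for particular parabolic subgroups in \cite{serganova,GS1}, generic weights were treated in \cite{coulembier}, and a stable range on super Grassmannians was treated in \cite{sam}. Coulembier \cite{coulembier} emphasizes the question of the full module structure for arbitrary weights and Borel subgroups. The cohomology can occupy many degrees and need not be semisimple, so a formula for composition multiplicities would leave this question open. We answer it by identifying the cohomology functor itself.

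The basic case is the following. Let $\bG=\GL(k|k)$, and let $\bP$ be a parabolic subgroup with Levi factor $\bL=\prod_j \GL(k_j|k_j)$. Taking cohomology on $\bG/\bP$ defines a functor $\RInd$ between the derived categories of the principal blocks of $\bL$ and $\bG$. On the other side, consider matrices with $k$ columns and many rows, stratified by the ranks of the submatrices formed by the last $i$ rows, for all $i$. The closures of the strata are determinantal varieties. The ordinary group $\GL_k$ acts by column operations, and a constructible complex that is equivariant for $\prod_j \GL_{k_j}$ can be averaged to one that is equivariant for $\GL_k$. Theorem~\ref{thm:principal} gives equivalences $\Phi$ and $\Phi_{\bk}$, which take representations of $\bG$ and of $\bL$ to perverse sheaves, and an isomorphism of functors
\[
  \Phi\circ \RInd \;\cong\; \Av\circ\,\Phi_{\bk}.
\]
The trivial representation corresponds to the constant sheaf. Averaging it produces the singular cohomology of $\GL_k/\prod_j\GL_{k_j}$, which is that of a partial flag variety. This accounts for the first factor in \cite{SS1}. The second factor has a topological meaning too: the linear strands of Lascoux's resolution correspond to the perverse cohomology of a direct image from the locus of matrices of full rank (Example~\ref{ex:lascoux}).

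Every other block of every $\GL(m|n)$ is obtained by deleting finitely many rows of the matrices (Theorem~\ref{thm:bwb}). The cohomology of an arbitrary homogeneous line bundle on an arbitrary complete flag supervariety is then either zero or, up to an explicit shift, given by
\[
  i_S^!\, i_T^*\Av(\mathcal{M}_1\boxtimes\cdots\boxtimes\mathcal{M}_k).
\]
Here each $\mathcal{M}_j$ lives on one column, and is the $!$- or $*$-extension of the constant sheaf from the complement of a hyperplane in a linear subspace. The maps $i_S$ and $i_T$ set certain rows equal to zero. All of these data are read off from the weight. A Krull--Schmidt argument extends the result to all irreducible bundles on all partial flag supervarieties, and the decomposition theorem gives a sufficient condition for their cohomology to be semisimple (Corollary~\ref{cor:irreducible}).

That blocks of $\GL(m|n)$ are equivalent to categories of perverse sheaves is not new. It follows from the work of Brundan and Stroppel \cite{BS,stroppel}, who compare both sides with Khovanov's arc algebras and suggest that a closer geometric connection may exist. Our contribution is to identify what coherent cohomology does under such an equivalence. The sheaves on matrices that we use, and their Ext algebras, are variants of those in the categorification of tensor products of $\mathfrak{sl}_2$-modules by Zheng \cite{zheng} and Webster \cite{webster}. The commutation rules in Lemma~\ref{lem:moves} go back to \cite{penkov}; Gruson and Serganova \cite{GS2} interpret similar rules as Clifford relations in the orthosymplectic case.

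The proof follows the strategy of Soergel \cite{soergel}. Each side has a family of Bott--Samelson objects and a cohomology functor, and we show that both functors embed the Ext groups in the operators on a polynomial ring, with the same image. Most of the work lies in an upper bound for the Ext groups of the supergroup. For this we use a Cousin filtration, as in \cite{kempf}, together with a weight estimate in the spirit of \cite{teleman}. To pass from Ext groups to functors, we use Deligne's observation that purity implies formality \cite[\S 5.3]{deligne}. Purity comes from Frobenius on one side, and from the Koszul grading of Brundan, Losev, and Webster \cite{BLW} on the other.

The article is arranged as follows. In \S\ref{sec:operators} we introduce the category of operators that models both sides, and give criteria for recognizing it. In \S\ref{sec:top} we apply these criteria to sheaves on matrices, and in \S\ref{sec:principal} to the principal block of $\GL(k|k)$. In \S\ref{sec:bwb} we pass to arbitrary blocks and arbitrary flag supervarieties, and work out some examples.

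Several questions remain. Our equivalences are built from Ext algebras, and we do not know an integral kernel for them. Nor do we prove that $\Phi_{\bk}$ can be taken to be the product of the equivalences for the factors of $\bL$, although it behaves that way on the objects that we need. For a general block of a general Levi subgroup, we determine the values of $\RInd$ on simple modules but do not identify the functor. Lastly, we do not treat the other classical supergroups. The isotropic Grassmannians in \cite{SS2} suggest that the periplectic theory should involve averaging from a general linear group to an orthogonal or symplectic group.

\section{Bott--Samelson operators} \label{sec:operators}

We work over $\bC$. Triangulated categories carry their standard dg enhancements, and functors between them are dg functors, taken up to quasi-equivalence. We write $\Ext^*(M,N)=\bigoplus_i\Hom(M,N[i])$. A complex is \textbf{semisimple} if it is a finite direct sum of shifts of simple objects. Our triangulated categories have the Krull--Schmidt property. Thus their split Grothendieck groups are free $\bZ[t^{\pm1}]$-modules, with $t$ acting by $[-1]$, and the class of an object determines it up to isomorphism.

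\subsection{The category $\cE_k$}

Let $R=\bC[y_1,\dots,y_k]$, with each $y_i$ of degree~2. Let $s_i$ be the automorphism that exchanges $y_i$ and $y_{i+1}$, and put $\partial_i=(y_i-y_{i+1})^{-1}(1-s_i)$. We define a graded linear category $\cE_k$. Its objects are the sequences $\ba\in\bZ^k$, and its morphisms are the linear operators on $R$ generated by the following ones:
\begin{itemize}
\item the identity operator $\ba\to\ba-e_i$;
\item multiplication by $y_i$, as a morphism $\ba\to\ba+e_i$;
\item the operator $s_i\colon\ba\to s_i\ba$;
\item the operator $\partial_i\colon\ba\to\ba$, provided that $a_i=a_{i+1}$.
\end{itemize}
Here $e_i$ is the $i$th basis vector. Note that multiplication by any element of $R$ is an endomorphism of any object. For a composition $\bk=(k_1,\dots,k_r)$ of $k$, the category $\cE_{\bk}=\cE_{k_1}\otimes\cdots\otimes\cE_{k_r}$ is a subcategory of $\cE_k$ with the same objects.

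\subsection{Recognition criterion}

Write $x_+=\max(x,0)$. For weakly increasing sequences $\ba$ and $\bb$, put
\[
  h_{\ba,\bb}(t)=\frac{1}{(1-t^2)^k}\sum_{w\in\fS_k}t^{d(w)},
  \qquad d(w)=2\sum_i(b_{w(i)}-a_i)_+-2\ell(w).
\]
Inequalities between Hilbert series are meant coefficientwise.

\begin{lemma} \label{lem:lower}
If $\ba$ and $\bb$ are weakly increasing, then the Hilbert series of $\cE_k(\ba,\bb)$ is at least $h_{\ba,\bb}$.
\end{lemma}

\begin{proof}
Choose generic real numbers $a'_1<\cdots<a'_k$ with $|a'_i-a_i|<1/2$, and choose $b'_i$ in the same way. Given $w$, move $k$ points along the real line at constant speeds, the $i$th going from $a'_i$ to $b'_{w(i)}$. At each moment, list the nearest integers to the points from left to right. When a point passes a half-integer, apply a generator of the first or second kind. When two points meet, they are adjacent and have the same nearest integer, and we apply the corresponding $\partial_i$. The composite $\theta_w\colon\ba\to\bb$ has degree $d(w)$, and its divided differences spell a reduced word for $w$. As an element of $\bC(y_1,\dots,y_k)\rtimes\fS_k$, it is therefore a nonzero multiple of $w$ plus a combination of shorter permutations. Hence the $\theta_w$ are linearly independent over $R$.
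\end{proof}

\begin{proposition} \label{prop:recognition}
Let $B_{\ba}$, for $\ba\in\bZ^k$, be objects of a triangulated category, and let $\HH$ be a graded functor to graded vector spaces with $\HH(B_{\ba})=R$. Assume that:
\begin{enumerate}
\item each generator of $\cE_k$ is induced by a morphism between the corresponding objects, and each $s_i$ is induced by an isomorphism;
\item if $\ba$ and $\bb$ are weakly increasing, then the Hilbert series of $\Ext^*(B_{\ba},B_{\bb})$ is at most $h_{\ba,\bb}$.
\end{enumerate}
Then $\HH$ maps $\Ext^*(B_{\ba},B_{\bb})$ isomorphically onto $\cE_k(\ba,\bb)$ for all $\ba$ and $\bb$.
\end{proposition}

\begin{proof}
Using the isomorphisms in (1), we may assume that $\ba$ and $\bb$ are weakly increasing. By (1), the image of $\HH$ contains $\cE_k(\ba,\bb)$. Now compare (2) with Lemma~\ref{lem:lower}.
\end{proof}

\subsection{Formality criterion}

Regard $\cE_{\bk}$ as a dg category with zero differential, and let $\Perf(\cE_{\bk})$ be its category of perfect dg modules. Let $F\colon\cC\to\cC'$ be a functor between idempotent complete triangulated categories. Suppose that objects $C_{\ba}$ generate $\cC$ as a thick subcategory, that the objects $F(C_{\ba})$ generate $\cC'$, and that on Ext groups between these generators $F$ is the inclusion $\cE_{\bk}\to\cE_k$.

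A \textbf{pure model} for $F$ is a dg model of its restriction to these generators in which the morphism complexes have a second grading, called weight, with the following two properties. Weight is compatible with differentials, with composition, and with $F$; and the $i$th cohomology of each morphism complex has weight $i$.

\begin{proposition} \label{prop:formal}
If $F$ has a pure model, then there are equivalences $\cC\simeq\Perf(\cE_{\bk})$ and $\cC'\simeq\Perf(\cE_k)$ that respect the generators and their Ext groups, and that identify $F$ with extension of scalars. Each equivalence depends only on the model of the category concerned.
\end{proposition}

\begin{proof}
For a morphism complex $M$, let $M_i$ be its weight $i$ part. The maps
\[
  M\longleftarrow\bigoplus_i\tau_{\le i}M_i\longrightarrow\bigoplus_i\rH^i(M_i)[-i]
\]
are quasi-isomorphisms, and they are compatible with composition and with $F$. Pass to perfect modules.
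\end{proof}

\section{Topological side: the determinantal varieties} \label{sec:top}

\subsection{Sheaves on matrices}

Let $Z\subset\bZ$ be a subset with finite complement, and let $(p,q]$ be an interval that contains this complement. Let $F$ be the vector space with basis indexed by $Z\cap(p,q]$. For $a\in\bZ$, let $F_a$ be the span of the basis vectors of index $\le a$. Put $\Mat=\Hom(\bC^k,F)$. For $I\subset Z\cap(p,q]$ with $|I|\le k$, let
\[
  O_I=\{\phi\in\Mat : \im\phi\cap F_a\ne\im\phi\cap F_{a-1}\text{ exactly when }a\in I\}.
\]
These are the orbits of the product of $\GL_k$ and the stabilizer of $F_\bullet$. Every $\GL_k$-equivariant local system on $O_I$ is constant.

Consider the objects of the $\GL_k$-equivariant derived category \cite{BL} of $\Mat$ that are constructible for this stratification. We call such an object $\mathcal{M}$ \textbf{perverse} if $\mathcal{M}[-kp]$ is perverse in the usual sense. We can increase $q$ by pushing forward along a closed embedding, and decrease $p$ by pulling back along a linear projection. Both functors are fully faithful and t-exact. Let $\cS_k(Z)$ be the direct limit, and put $\cS_k=\cS_k(\bZ)$. An order-preserving bijection $Z\to\bZ$ identifies $\cS_k(Z)$ with $\cS_k$.

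After decreasing $p$, the preimage of any stratum has a dense stratum $O_I$ with $|I|=k$. So the simple perverse objects of $\cS_k(Z)$ are the intersection complexes $\IC_I$, where $I$ is a $k$-element subset of $Z$. The closure order is the componentwise order on increasing sequences. These strata are affine, so the $!$- and $*$-extensions of the constant perverse sheaf on $O_I$ are perverse. We call them $\Delta_I$ and $\nabla_I$. They are the projective cover and the injective hull of $\IC_I$ in the Serre subcategory generated by the $\IC_J$ with $J\le I$. If $Z=\bZ$, then the constant perverse sheaf on $O_I$ is $\bC[\sum_{i\in I}i+\binom k2]$. In $\cS_1$ we have $\IC_a=\bC_{F_a}[a]$, and both $\Delta_a$ and $\nabla_a$ have composition factors $\IC_a$ and $\IC_{a-1}$.

For a composition $\bk$ of $k$, let $\GL_{\bk}=\prod_j\GL_{k_j}$. Let $\cS_{\bk}$ be the triangulated category of $\GL_{\bk}$-equivariant complexes generated by external products of objects of the $\cS_{k_j}$. The \textbf{averaging functor} $\Av$ is the right adjoint to forgetting from $\GL_k$ to $\GL_{\bk}$. Concretely, it is the direct image along $\GL_k\times^{\GL_{\bk}}\Mat\to\Mat$. It is transitive, and it commutes with changing $p$ and $q$. For $I=\{i_1<\cdots<i_k\}$ we have
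\begin{equation} \label{eq:av-nabla}
  \Av(\nabla_{i_1}\boxtimes\cdots\boxtimes\nabla_{i_k})\cong\nabla_I[-\tbinom k2],
\end{equation}
because $\GL_k\times^{\GL_1^k}\prod_j(F_{i_j}\setminus F_{i_j-1})$ is a bundle over $O_I$ whose fibers are affine spaces.

\subsection{Bott--Samelson sheaves}

For $\ba\in\bZ^k$, put
\[
  \cB_{\ba}=\Av(\bC_{F_{a_1}}\boxtimes\cdots\boxtimes\bC_{F_{a_k}}).
\]
Permuting the columns shows that its isomorphism class does not depend on the order of the $a_i$. Suppose that $\ba$ is weakly increasing. Let $Y_{\ba}$ be the variety of pairs $(\phi,E_\bullet)$, where $E_\bullet$ is a complete flag in $\bC^k$ and $\phi(E_i)\subset F_{a_i}$ for all $i$. This is a vector bundle over the flag variety, and $\cB_{\ba}$ is the direct image of $\bC$ under the Kempf collapsing $Y_{\ba}\to\Mat$.

\begin{lemma} \label{lem:span}
The complexes $\cB_{\ba}$ are semisimple. Up to shift, each $\IC_I$ is a summand of one of them, and its class in the split Grothendieck group is a $\bQ(t)$-linear combination of their classes. If $Z=\bZ$, then the graded multiplicities in $\cB_{\ba}[\sum_i a_i+\binom k2]$ are invariant under $t\mapsto t^{-1}$.
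\end{lemma}

\begin{proof}
The first and last claims follow from the decomposition theorem \cite{BBD} and Verdier duality. Fix $(p,q]$, and let $I=\{i_1<\cdots<i_r\}$ index a stratum. For $\ba=(p,\dots,p,i_1,\dots,i_r)$, the image of $Y_{\ba}$ is the closure of $O_I$. So the multiplicities of the intersection complexes in these $\cB_{\ba}$ form a finite triangular matrix with nonzero diagonal entries.
\end{proof}

In particular, $\Av$ maps $\cS_{\bk}$ to $\cS_k$.

\begin{proposition} \label{prop:top}
Equivariant cohomology identifies $\Ext^*(\cB_{\ba},\cB_{\bb})$, computed in $\cS_k$, with $\cE_k(\ba,\bb)$. The functor $\Av\colon\cS_{\bk}\to\cS_k$ is equivalent to extension of scalars $\Perf(\cE_{\bk})\to\Perf(\cE_k)$, and the equivalence on $\cS_k$ does not depend on $\bk$.
\end{proposition}

\begin{proof}
Let $\HH$ be equivariant cohomology. It is unchanged by averaging, and it takes external products to tensor products. Hence $\HH(\cB_{\ba})=R$, where $y_i$ is the Euler class of a coordinate line in the $i$th column. We check the hypotheses of Proposition~\ref{prop:recognition}.

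The restriction map $\bC_{F_a}\to\bC_{F_{a-1}}$ and the Gysin map $\bC_{F_{a-1}}\to\bC_{F_a}[2]$ give the first two kinds of generators. Exchanging two columns gives $s_i$. For $k=2$ we have $\cB_{a,a}\cong\bC_{F_a\times F_a}\otimes\rH^*(\mathbb{P}^1)$. So every $R^{\fS_2}$-linear operator on $R$, and in particular $\partial_1$, is induced by an endomorphism of $\cB_{a,a}$. Transitivity then gives $\partial_i$ for all $k$.

Now let $\ba$ and $\bb$ be weakly increasing. As in \cite[\S 8.6]{CG}, the group $\Ext^j(\cB_{\ba},\cB_{\bb})$ is the equivariant Borel--Moore homology of $Y_{\ba}\times_{\Mat}Y_{\bb}$ in degree $2\dim Y_{\bb}-j$. Stratify this variety by the relative position $w$ of the two flags. The stratum is a vector bundle of rank $\sum_i(\min(a_i,b_{w(i)})-p)$ over an orbit of dimension $\binom k2+\ell(w)$. It contributes a free $R$-module with one generator, in degree $d(w)$. This gives the required bound and proves the first statement. Since $\HH$ is compatible with $\Av$, that functor induces the inclusion $\cE_{\bk}\to\cE_k$.

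It remains to find a pure model. All of our varieties and maps are defined over $\bZ$, and the computation above is valid for $\ell$-adic sheaves over any algebraically closed field. By specialization \cite[\S 6.1]{BBD}, we may work over the algebraic closure of a finite field, with coefficients in $\overline{\bQ}_\ell\cong\bC$. Frobenius weights then grade the morphism complexes, compatibly with composition and with direct and inverse images; this is the content of the theory of graded sheaves in \cite{HL}. The functor $\HH$ is faithful on our generators and commutes with Frobenius, and the degree $i$ part of $R$ has weight $i$. So $\Ext^i$ has weight $i$, and Proposition~\ref{prop:formal} applies.
\end{proof}

\subsection{Deleting a row}

For $a\in Z$, let $i_a$ be the inclusion of the matrices whose $a$th row is zero. We obtain functors $i_a^!,i_a^*\colon\cS_k(Z)\to\cS_k(Z\setminus\{a\})$ of finite cohomological amplitude.

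\begin{lemma} \label{lem:row}
If $a\in I$, then $i_a^!\nabla_I=0$ and $i_a^*\Delta_I=0$. If $a\notin I$, and $c$ is the number of elements of $I$ larger than $a$, then
\[
  i_a^!\nabla_I\cong\nabla_I[-c],\qquad i_a^!\Delta_I\cong\Delta_I[-c],\qquad
  i_a^*\Delta_I\cong\Delta_I[c],\qquad i_a^*\nabla_I\cong\nabla_I[c].
\]
\end{lemma}

\begin{proof}
If $a\in I$, then no matrix in $O_I$ has zero $a$th row, and we apply base change. Suppose that $a\notin I$, and let $\pi$ be the map that deletes the $a$th row. It makes $O_I$ a vector bundle of rank $c$ over the stratum with the same label, and $i_a$ is the zero section. Base change gives the first and third formulas. The sheaves are equivariant for scaling the $a$th row, so the contraction principle (see \cite{braden}) gives $i_a^!\cong\pi_!$ and $i_a^*\cong\pi_*$ on them. This gives the other two formulas.
\end{proof}

\section{Supergroup side: the principal block} \label{sec:principal}

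\subsection{The induction product} \label{ss:product}

Let $\cF(m|n)$ be the category of finite-dimensional representations of $\GL(m|n)$ whose parity is given by the action of $\mathrm{diag}(1_m,-1_n)$. We recall some facts from \cite{brundan,BS}.

The blocks of the various $\cF(m|n)$ are indexed by triples $(S,T,k)$, where $S$ and $T$ are disjoint finite subsets of $\bZ$, $m=|S|+k$, and $n=|T|+k$. We write $\cF_{S,T,k}$ for the block and call $S\cup T$ its \textbf{core}. Blocks are distinguished by their central characters. The simple objects $L_I$ of $\cF_{S,T,k}$ are indexed by the $k$-element subsets $I$ of $\bZ\setminus(S\cup T)$. The highest weight $(\lambda|\mu)$ of $L_I$ is determined by
\[
  \{\lambda_i-i+1\}=S\cup I,\qquad \{-\mu_j-m+j\}=T\cup I.
\]
Each block is a Koszul highest weight category for the componentwise order, with enough projectives and injectives. Its standard and costandard objects $\Delta_I$ and $\nabla_I$ are the Kac modules and the dual Kac modules. Twisting the linear dual by the inverse supertranspose gives a duality $M\mapsto M^\vee$ that fixes the simple modules. Ext groups can be computed in all algebraic representations, or by Lie superalgebra cohomology relative to the even part. The \textbf{principal block} of $\GL(k|k)$ is $\cF_{\emptyset,\emptyset,k}$; for $k=1$ its simple objects are the powers $L_a=\Ber^a$ of the Berezinian.

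For $M\in\Db(\cF(m|n))$ and $N\in\Db(\cF(m'|n'))$, define
\[
  M*N=\rR\Gamma\big(\Gr,\ M(\cQ)\otimes(N\otimes\Ber^{m-n})(\cR)\big).
\]
Here $\Gr$ is the super Grassmannian of rank $m|n$ quotients of $\bC^{m+m'|n+n'}$, with tautological quotient $\cQ$ and subbundle $\cR$, and $M(\cQ)$ is the associated bundle. This product is associative. Up to the indicated twists, an $r$-fold product is the cohomology of a homogeneous bundle on a flag supervariety with $r$ graded pieces. The products of simple modules are exactly the complexes $\rR\Gamma(\bG/\bP,\mathcal{V})$ with $\mathcal{V}$ irreducible. We often write $MN$ for $M*N$.

Let $\psi_a$ be the character $\Ber^a$ of $\GL(1|0)$, and let $\bar\psi_a$ be the character $\Ber^{a-1}$ of $\GL(0|1)$.

\begin{lemma} \label{lem:moves}
We have the following:
\begin{enumerate}
\item $\psi_a\psi_a=0$, and $\psi_a\psi_b\cong\psi_b\psi_a[-1]$ if $a<b$.
\item $\bar\psi_a\bar\psi_a=0$, and $\bar\psi_a\bar\psi_b\cong\bar\psi_b\bar\psi_a[-1]$ if $a>b$.
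\item $\psi_a\bar\psi_b\cong\bar\psi_b\psi_a$ if $a\ne b$, while $\psi_a\bar\psi_a\cong\nabla_a$ and $\bar\psi_a\psi_a\cong\Delta_a$.
\item $L_b\psi_a\cong\psi_aL_b[\epsilon]$ and $L_b\bar\psi_a\cong\bar\psi_aL_b[-\epsilon]$, where $\epsilon=1$ if $b\ge a$ and $\epsilon=-1$ if $b<a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) are Bott's theorem on $\mathbb{P}^1$. In (3), the two products are the dual Kac module and the Kac module of $\GL(1|1)$ with highest weight $(a|-b)$, and they are simple if $a\ne b$. In (4), each product is the cohomology of a line bundle on $\mathbb{P}^{1|1}$. Let $\bV$ be the standard representation of $\GL(2|1)$. If $b\ge a$, then $L_b\psi_a$ is $\Ber^b\otimes\Sym^{b-a}\bV^*$ in degree~0, and by Serre duality $\psi_aL_b$ is the same module in degree~1. If $b<a$, then $\psi_aL_b$ is $\Ber^{b+1}\otimes\Sym^{a-b-1}\bV$ in degree~0, and $L_b\psi_a$ is the same module in degree~1. The case of $\bar\psi_a$ follows by reversing the parity of $\bV$.
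\end{proof}

For a finite set $A\subset\bZ$, let $\psi_A$ be the product of the $\psi_a$ in decreasing order, and let $\bar\psi_A$ be the product of the $\bar\psi_a$ in increasing order. These are simple modules by the Borel--Weil theorem. The product of a $\GL(m|0)$-module and a $\GL(0|n)$-module, in either order, is a coinduced module, and so in $\cF_{S,T,k}$ we have
\begin{equation} \label{eq:kac}
  \nabla_I\cong\psi_{S\cup I}\bar\psi_{T\cup I},\qquad \Delta_I\cong\bar\psi_{T\cup I}\psi_{S\cup I}.
\end{equation}
In the principal block, Lemma~\ref{lem:moves} now gives, for $I=\{i_1<\cdots<i_k\}$,
\begin{equation} \label{eq:prod-nabla}
  \nabla_{i_1}*\cdots*\nabla_{i_k}\cong\nabla_I[-\tbinom k2].
\end{equation}

\subsection{Statement of results}

The following notation is in force for the rest of \S\ref{sec:principal}.
\begin{itemize}
\item $\bV=\bV_1\oplus\cdots\oplus\bV_r$ with $\dim\bV_j=k_j|k_j$, and $\bG=\GL(\bV)=\GL(k|k)$.
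\item $\bP$ is the stabilizer of the subspaces $\bV_{>j}=\bV_{j+1}\oplus\cdots\oplus\bV_r$, and $\bL=\prod_j\GL(\bV_j)$. The Lie superalgebras are $\fg$, $\fp$, and $\fl$, and $\fu$ is the nilradical of $\fp$.
\item $z$ is the central element of $\fl$ that acts by $j$ on $\bV_j$. It has positive eigenvalues on $\fu$, and it acts by zero on the principal block of $\bL$.
\item $\cD_k$ and $\cD_{\bk}$ are the bounded derived categories of the principal blocks of $\bG$ and $\bL$.
\item $\RInd\colon\cD_{\bk}\to\cD_k$ takes a complex of $\bL$-modules to the cohomology of the associated bundles on $\bG/\bP$. Thus $\RInd(M_1\boxtimes\cdots\boxtimes M_r)=M_1*\cdots*M_r$. It lands in the principal block because the center of $\mathrm{U}(\fg)$ acts through the Harish-Chandra homomorphism to the center of $\mathrm{U}(\fl)$.
\end{itemize}

\begin{theorem} \label{thm:principal}
There is a t-exact equivalence $\Phi\colon\cD_k\to\cS_k$, and for each composition $\bk$ of $k$ there is a t-exact equivalence $\Phi_{\bk}\colon\cD_{\bk}\to\cS_{\bk}$, such that the following hold:
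\begin{enumerate}
\item $\Phi$ takes $L_I$, $\Delta_I$, and $\nabla_I$ to $\IC_I$, $\Delta_I$, and $\nabla_I$, and $\Phi_{\bk}$ takes $L_{I_1}\boxtimes\cdots\boxtimes L_{I_r}$ to $\IC_{I_1}\boxtimes\cdots\boxtimes\IC_{I_r}$.
\item There is an isomorphism of functors $\Phi\circ\RInd\cong\Av\circ\,\Phi_{\bk}$.
\item Suppose that each $M_j\in\cD_{k_j}$ is a simple module, a dual Kac module, or a Kac module of $\GL(1|1)$. Then
\[
  \Phi(M_1*\cdots*M_r)\cong\Av(\Phi M_1\boxtimes\cdots\boxtimes\Phi M_r).
\]
\end{enumerate}
\end{theorem}

\subsection{Bott--Samelson complexes} \label{ss:bs}

Write an odd element of $\fg$ as a pair $(f,g)$ of $k\times k$ matrices. Since $\fg_1$ acts by zero on the Berezinian, we have
\[
  \Ext^*(\bC,\Ber^c)=(\Sym(\fg_1^*)\otimes\Ber^c)^{\bG_\ord}.
\]
For $c=0$ this is the polynomial ring on the coefficients of the characteristic polynomial of $fg$. In general it is free of rank one over that ring, generated by the $|c|$th power of $\det f$ or of $\det g$, according to the sign of $c$.

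Put $\one_c=\Ber^c[-kc]$. One of the determinants is a morphism $u\colon\one_c\to\one_{c-1}$. We normalize it so that its restriction to $\GL(1|1)^k$ is $u\boxtimes\cdots\boxtimes u$. For $M$ in $\cD_k$ or $\cD_{\bk}$, define
\[
  \HH(M)=\varinjlim_c\,\Ext^*(\one_c,M),
\]
where the transition maps are given by $u$. This functor takes external products to tensor products. The eigenvalues of $z$ on the higher cohomology of $\fu$ are negative, so Frobenius reciprocity and the Hochschild--Serre spectral sequence give
\begin{equation} \label{eq:frob}
  \Ext^*_{\bG}(\one_c,\RInd M)=\Ext^*_{\bP}(\one_c,M)=\Ext^*_{\bL}(\one_c,M).
\end{equation}
In particular, $\HH\circ\RInd=\HH$.

For $k=1$, write $\Ext^*(\bC,\bC)=\bC[y]$. Then $\Ext^*(\one_a,\one_b)$ is a free $\bC[y]$-module with one generator, in degree $2(b-a)_+$. We have $\HH(\one_a)=\bC[y]$, and $u$ induces the identity operator. There is a morphism $v\colon\one_{a-1}\to\one_a[2]$ with $uv=y$, and it induces multiplication by $y$.

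For general $k$ and $\ba\in\bZ^k$, define
\[
  B_{\ba}=\one_{a_1}*\cdots*\one_{a_k}=\rR\Gamma(X,\cL_{\ba})[-\textstyle\sum_i a_i].
\]
Here $X=\bG/\bP$ for $\bk=(1,\dots,1)$, and $\cL_{\ba}$ is the line bundle associated with $\bigotimes_i\Ber(\bV_i)^{a_i}$. By \eqref{eq:frob}, we have $\HH(B_{\ba})=R$. The ring $\Ext^*_{\bG}(\bC,\bC)$ acts on it through an isomorphism with $R^{\fS_k}$; in the language of \cite{SS1}, $R$ is the splitting ring of the characteristic polynomial of $fg$. Moreover,
\begin{equation} \label{eq:ideal}
  \Ext^*(\one_c,B_{\ba})\to\HH(B_{\ba})\ \text{ is injective, with image }\ \textstyle\prod_iy_i^{(a_i-c)_+}R.
\end{equation}

The even dimension of $X$ is $k(k-1)$. Its Berezinian sheaf is equivariantly trivial, since each $\bV_i$ has superdimension zero. So Serre duality \cite{HW} gives
\begin{equation} \label{eq:serre}
  B_{\ba}^*\cong B_{-\ba}[k(k-1)],\qquad
  \rR\Gamma(X,\cL_{a_1,\dots,a_k})^\vee\cong\rR\Gamma(X,\cL_{a_k,\dots,a_1})[k(k-1)].
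\end{equation}
For the second formula, note that the inverse supertranspose inverts the Berezinians and takes $\bP$ to the opposite parabolic subgroup.

\begin{lemma} \label{lem:rank2}
Let $k=2$. The operator $\partial_1$ is induced by an endomorphism of $B_{a,a}$, and $s_1$ is induced by an isomorphism $B_{a,b}\to B_{b,a}$.
\end{lemma}

\begin{proof}
We may assume that $d=b-a\ge0$. Let $\cJ$ be the ideal of $X_\ord=\mathbb{P}^1\times\mathbb{P}^1$ in $X$. Then $\cJ/\cJ^2=\cO(-1,-1)^{\oplus2}$, so the graded pieces of the $\cJ$-adic filtration on $\cL_{a,b}$ are
\[
  \cO(-d,d),\qquad \cO(-d-1,d-1)^{\oplus2},\qquad \cO(-d-2,d-2).
\]

\textbf{Case $d=0$.} We may take $a=0$. The cohomology is one-dimensional in degrees 0 and 2, and $\bG$ acts trivially on it by Serre duality. The elements $1,y_1\in R$ define a map $\bC\oplus\bC[-2]\to B_{0,0}$, and it induces an isomorphism on $\Ext^*(\bC,-)$. The lowest cohomology module of its cone would contribute to $\Ext^*(\bC,-)$, so the cone is zero. Thus $\HH$ identifies $\Ext^*(B_{0,0},B_{0,0})$ with the algebra of all $R^{\fS_2}$-linear operators on $R$.

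\textbf{Case $d=1$.} Now $B_{a,b}$ is a two-dimensional module placed in degree $2b$. By \eqref{eq:ideal}, the elements $1$ and $y_2$ define nonzero maps to it from $\one_b$ and $\one_a[-2]$. These are distinct characters placed in degree $2b$, so $\one_b\oplus\one_a[-2]\cong B_{a,b}$. The elements $1$ and $y_1$ do the same for $B_{b,a}$. The resulting isomorphism $B_{a,b}\to B_{b,a}$ induces $s_1$.

\textbf{Case $d\ge2$.} The only cohomology is $M=\rH^1(X,\cL_{a,b})$. As a representation of $\mathbf{SL}_2\times\mathbf{SL}_2$ it has four constituents, with highest weights $(d-2,d)$, $(d-1,d-1)$, $(d-1,d-1)$, and $(d,d-2)$. Grade a simple module in the principal block by the action of $\mathrm{diag}(1,1,0,0)$. Its top piece has highest weight of the form $(j,j)$, by \S\ref{ss:product}. So does its bottom piece, as we see by passing to the linear dual. If the two pieces coincide, then $\fg_1$ acts by zero and $j=0$. Hence each composition factor of $M$ contains both copies of $(d-1,d-1)$, and so $M$ is simple. By \eqref{eq:serre}, there is an isomorphism $B_{a,b}\to B_{b,a}$.

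The induced operator $\theta$ is $R^{\fS_2}$-linear of degree zero. By \eqref{eq:ideal} with $c=b-j$, it maps $y_2^j$ to a scalar multiple of $y_1^j$ for $j=0,1,2$. Write $\theta(1)=\alpha$ and $\theta(y_2)=\beta y_1$. From $y_2^2=(y_1+y_2)y_2-y_1y_2$ we get $\theta(y_2^2)=\beta y_1^2+(\beta-\alpha)y_1y_2$. So $\alpha=\beta$ and $\theta=\alpha s_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:principal}: part 1}

We first compute the Ext groups between the complexes $B_{\ba}$. There are $(k!)^2$ orbits in $X_\ord\times X_\ord$. The main point is that, for increasing sequences, only $k!$ of them contribute.

\begin{proposition} \label{prop:upper}
If $\ba$ and $\bb$ are weakly increasing, then the Hilbert series of $\Ext^*(B_{\ba},B_{\bb})$ is at most $h_{\ba,\bb}$.
\end{proposition}

\begin{proof}
Put $\cL=\cL_{-\ba}\boxtimes\cL_{\bb}$. By \eqref{eq:serre},
\begin{equation} \label{eq:ext}
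  \Ext^*(B_{\ba},B_{\bb})=\rH^*\big(\bG,\rR\Gamma(X\times X,\cL)\big)[k(k-1)+\textstyle\sum_i(a_i-b_i)].
\end{equation}
Filter $\rR\Gamma(X\times X,\cL)$ by local cohomology along the $\bG_\ord$-orbits. Each orbit contains a point fixed by the diagonal torus $\bT$. We may take this point to be given by the flag $\bV_{>\bullet}$ and the flag $\bV'_{>\bullet}$ of a second decomposition $\bV=\bigoplus_j\bV'_j$ into coordinate subspaces of dimension $1|1$. Let $\bH=\bP\cap\bP'$ be its stabilizer. Then $\bG/\bH$ is a smooth locally closed subsupervariety of $X\times X$ with normal space $N=\fg/(\fp+\fp')$. Let $c$ be the even dimension of $N$.

The local cohomology sheaf of $\cL$ along $\bG/\bH$ lies in degree $c$. The annihilators of the powers of the ideal of $\bG/\bH$ form an exhaustive filtration of it. The graded pieces are the homogeneous bundles associated with the $\bH$-modules
\[
  \chi\otimes\Ber(N)\otimes\Sym^e(N)\quad(e\ge0),\qquad
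  \chi=\bigotimes_i\Ber(\bV_i)^{-a_i}\otimes\bigotimes_j\Ber(\bV'_j)^{b_j}.
\]
By Shapiro's lemma, the contribution of the orbit to the cohomology of $\bG$ is therefore bounded by the cohomology of the Chevalley--Eilenberg complex
\begin{equation} \label{eq:ce}
  \big({\textstyle\bigwedge^\bullet}(\fh/\ft)^*\otimes\Sym(N)\otimes\Ber(N)\otimes\chi\big)^{\bT}[-c],
\end{equation}
where exterior and symmetric powers are taken in the super sense.

Suppose that \eqref{eq:ce} is nonzero. For $0<i<k$, let $\gamma_i$ be the cocharacter with weight 1 on $\bV_{>i}$ and weight 0 on $\bV_{\le i}$. Define $\gamma'_j$ in the same way. The weights of $(\fh/\ft)^*$ and of $N$ pair nonpositively with all of these cocharacters. Hence $\Ber(N)\otimes\chi$ must pair nonnegatively with all of them.

To compute the pairings, put $\alpha_i=a_{i+1}-a_i\ge0$ and $\beta_j=b_{j+1}-b_j\ge0$, and let
\[
  m_{ij}=\sdim(\bV_{>i}\cap\bV'_{>j})\qquad(0\le i,j\le k).
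\]
This vanishes if $i$ or $j$ is $0$ or $k$. Summation by parts gives
\[
  \langle\chi,\gamma_i\rangle=\sum_j\beta_jm_{ij},\qquad
  \langle\chi,\gamma'_j\rangle=-\sum_i\alpha_im_{ij}.
\]
Fix $i$ and put $n_j=m_{i,j-1}-m_{ij}$. Then $\sdim(\bV_{>i}\cap\bV'_j)=n_j$ and $\sdim(\bV_{\le i}\cap\bV'_j)=-n_j$, and $\sum_jn_j=0$. The cocharacter $\gamma_i$ has weight $-1$ on the subspace $\bigoplus_{j'<j}\Hom(\bV_{>i}\cap\bV'_j,\bV_{\le i}\cap\bV'_{j'})$ of $N$, and weight 0 on a complement. Thus
\[
  \langle\Ber(N),\gamma_i\rangle=\sum_{j'<j}n_jn_{j'}=-q_i,\qquad
  q_i=\frac12\sum_j(m_{i,j-1}-m_{ij})^2.
\]
Likewise $\langle\Ber(N),\gamma'_j\rangle=-q'_j$, where $q'_j=\frac12\sum_i(m_{i-1,j}-m_{ij})^2$. We conclude that
\begin{equation} \label{eq:ineq}
  \sum_j\beta_jm_{ij}\ge q_i\ge0,\qquad -\sum_i\alpha_im_{ij}\ge q'_j\ge0.
\end{equation}
Multiply these inequalities by $\alpha_i$ and $\beta_j$ respectively, and add them all. The left sides cancel, so $\beta_jq'_j=0$ for all $j$. If $q'_j=0$, then $m_{ij}=0$ for all $i$. Hence $\beta_jm_{ij}=0$ for all $i$ and $j$. The first inequality in \eqref{eq:ineq} now gives $q_i=0$, and so every $m_{ij}$ vanishes.

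It follows that each $\bV_i\cap\bV'_j$ has superdimension zero. Therefore $\bV_i=\bV'_{w(i)}$ for some $w\in\fS_k$. For this orbit, $\Ber(N)$ is trivial, $c=k(k-1)-2\ell(w)$, and $\chi$ pairs to zero with each $\gamma_i$. The $\gamma_i$-invariants in \eqref{eq:ce} then involve only $\Sym^0(N)$ and $\bigwedge^\bullet(\fl/\ft)^*$, so \eqref{eq:ce} computes $\rH^*(\bL,\chi)[-c]$. After the shift in \eqref{eq:ext}, this becomes $\bigotimes_i\Ext^*(\one_{a_i},\one_{b_{w(i)}})[2\ell(w)]$, which has Hilbert series $t^{d(w)}(1-t^2)^{-k}$.
\end{proof}

\begin{corollary} \label{cor:ext}
The functor $\HH$ identifies $\Ext^*(B_{\ba},B_{\bb})$ with $\cE_k(\ba,\bb)$. On external products of Bott--Samelson complexes, $\RInd$ induces the inclusion $\cE_{\bk}\to\cE_k$.
\end{corollary}

\begin{proof}
The generators of $\cE_k$ are induced by products of $u$, $v$, and the morphisms in Lemma~\ref{lem:rank2} with identity maps. So the first statement follows from Propositions~\ref{prop:recognition} and~\ref{prop:upper}. The second follows from $\HH\circ\RInd=\HH$.
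\end{proof}

\subsection{Proof of Theorem~\ref{thm:principal}: part 2}

Next we locate the simple modules. By Corollary~\ref{cor:ext}, Proposition~\ref{prop:top}, and Lemma~\ref{lem:span}, there is a fully faithful additive functor $\Theta$ from the semisimple complexes in $\cS_k$ to $\cD_k$ that commutes with shifts and takes $\cB_{\ba}$ to $B_{\ba}$.

\begin{proposition} \label{prop:simple}
We have $\Theta(\IC_I)\cong L_I$. In particular, the complexes $B_{\ba}$ are semisimple, and they generate $\cD_k$ as a thick subcategory.
\end{proposition}

\begin{proof}
Put $M=\Theta(\IC_I)$. By \eqref{eq:serre} and Lemma~\ref{lem:rank2}, the complex $B_{\ba}[\sum_ia_i+\binom k2]$ is self-dual. Consider the involution of the split Grothendieck group of semisimple complexes that inverts $t$ and fixes the classes of the $\IC_J$. By Lemma~\ref{lem:span}, the functor $\Theta$ intertwines it with $(-)^\vee$ on the classes of the $\cB_{\ba}$, and hence on all classes. So $M^\vee\cong M$.

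Let $n$ be the top degree in which $M$ has cohomology, and let $L$ be a simple quotient of $\rH^n(M)$. By self-duality, $-n$ is the bottom degree and $L$ embeds in $\rH^{-n}(M)$. The composite $M\to L[-n]\to M[-2n]$ is nonzero on $\rH^n$. But $\IC_I$, and hence $M$, has no self-extensions of negative degree, and has only scalar endomorphisms. So $n=0$ and $M\cong L$.

Thus $\Theta(\IC_I)=L_{\sigma(I)}$ for an injective map $\sigma$. The induced map of ordinary Grothendieck groups takes $[\cB_{\ba}]$ to $[B_{\ba}]$. For $k=1$, the object $\nabla_a$ has composition factors labeled $a$ and $a-1$ on both sides. By multilinearity, \eqref{eq:av-nabla}, and \eqref{eq:prod-nabla}, the map takes $[\nabla_J]$ to $[\nabla_J]$ for all $J$. So the multiplicity of $\IC_I$ in the sheaf $\nabla_J$ equals that of $L_{\sigma(I)}$ in the module $\nabla_J$. Taking $J=I$ gives $\sigma(I)\le I$, and taking $J=\sigma(I)$ gives $I\le\sigma(I)$.
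\end{proof}

\subsection{Proof of Theorem~\ref{thm:principal}: part 3}

It remains to construct a pure model for $\RInd$. Order a basis of $\bV$ so that the parities alternate and the $\bV_j$ are consecutive blocks. Let $\mathsf{O}$ be the integral BGG category of $\fg$ for the upper triangular Borel subalgebra, with the same parity convention as before. We use the following results of \cite{BLW}. The category $\mathsf{O}$ and its parabolic subcategories are highest weight categories with enough projectives and injectives. Moreover, $\mathsf{O}$ is the category of finite-dimensional modules over a locally unital graded algebra $A$ that is standard Koszul. We call this grading the weight, and we place simple modules in weight zero. All that we need from standard Koszulity is that $\Ext^1$ from a Verma module to a simple module has weight~1, and dually for $\Ext^1$ from a simple module to a dual Verma module.

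A Serre subcategory of $\mathsf{O}$ is the module category of a quotient of $A$ by idempotents, and a Serre quotient is the module category of a corner algebra. So every Serre subquotient inherits a grading. The inclusion and quotient functors, their adjoints, and their derived functors all lift to graded modules. In particular, the principal block of $\bG$ acquires a grading that does not depend on $\bk$.

Let $\mathsf{O}_{\ge0}$ be the Serre subcategory on which $z$ has nonnegative eigenvalues. Taking the kernel of $z$ is an exact functor from $\mathsf{O}_{\ge0}$ to the part $\mathsf{O}_{\fl}$ of the BGG category of $\fl$ on which $z=0$. Its right adjoint $\Coind$ is coinduction from $\fp$, where we keep only finite sums of weight vectors. Its left adjoint is induction from the opposite parabolic subalgebra. Both adjoints are exact and fully faithful. So $\mathsf{O}_{\fl}$ is a Serre quotient of $\mathsf{O}_{\ge0}$. It contains the principal block of $\bL$ as a Serre subcategory, and that block is therefore graded as well.

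\begin{lemma} \label{lem:pure}
If $L$ and $L'$ are simple modules in the principal block of $\bL$, then $\Ext^i_{\bL}(L,L')$ has weight $i$. In particular, this holds for $\bL=\bG$.
\end{lemma}

\begin{proof}
The block is Koszul, so its Ext algebra is generated by $\Ext^1$. We may thus take $i=1$ and compute in $\mathsf{O}_{\fl}$. If the highest weight of $L'$ is not lower than that of $L$, then $\Ext^1(L,L')$ embeds in $\Ext^1(M,L')$, where $M$ is the Verma module with head $L$. The left adjoint above takes $M$ to a Verma module of $\fg$, and $L'$ is the image of a simple $\fg$-module. By adjunction, $\Ext^1(M,L')$ has weight~1. In the remaining case, use the dual Verma module with socle $L'$ and the right adjoint.
\end{proof}

\begin{lemma} \label{lem:graded}
The functor $\RInd$ lifts to the derived categories of graded modules.
\end{lemma}

\begin{proof}
Let $\mathsf{O}'$ be the parabolic subcategory of locally $\fl_0$-finite modules. In the category of all $(\fg,\fl_0)$-modules, there are no higher extensions from a parabolic Verma module to a dual one. Hence there are none from a projective object of $\mathsf{O}'$ to an injective one. Using an injective resolution in $\mathsf{O}'$, we see that there are none from a projective object to any object of $\mathsf{O}'$. So Ext groups in $\mathsf{O}'$ agree with those of $(\fg,\fl_0)$-modules. For $M\in\cD_{\bk}$ and $N\in\cD_k$, this gives natural quasi-isomorphisms
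\[
  \RHom_{\bG}(N,\RInd M)\simeq\RHom_{(\fp,\fl_0)}(N,M)\simeq\RHom_{\mathsf{O}'}(N,\Coind M).
\]
Thus $\RInd$ is $\Coind$ followed by the derived right adjoint of the inclusion of the principal block of $\bG$ in $\mathsf{O}'$; compare \cite[\S 3]{coulembier}. Both functors have graded lifts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:principal}]
Write $\langle n\rangle$ for the shift of weight, normalized so that a class of degree $i$ and weight $n$ is a graded morphism to $L'[i]\langle n\rangle$. Call a complex of graded modules \textbf{pure} if it is a direct sum of objects $L[i]\langle i\rangle$ with $L$ simple. By Lemma~\ref{lem:pure}, $\Ext^i$ between pure complexes has weight~$i$.

For $\ba\in\bZ^k$, let $C_{\ba}\in\cD_{\bk}$ be the external product of Bott--Samelson complexes given by cutting $\ba$ into pieces of lengths $k_j$. Then $\RInd C_{\ba}=B_{\ba}$. By Proposition~\ref{prop:simple}, $C_{\ba}$ has a pure lift. Applying Lemma~\ref{lem:graded}, we get a graded lift of $B_{\ba}$. Since $B_{\ba}$ is semisimple and forgetting the grading is faithful, this lift has the form $\bigoplus_nN_n\langle n\rangle$ with each $N_n$ pure. A morphism whose weight equals its degree has no components between different values of $n$. This applies to the endomorphisms $y_i$ of $B_{\ba}$, which come from $C_{\ba}$. Since $\HH$ is faithful and $\HH(B_{\ba})$ is an indecomposable $R$-module, only one value $n(\ba)$ occurs. It also applies to the nonzero maps $B_{\ba}\to B_{\ba-e_i}$, and so $n(\ba)$ does not depend on $\ba$. After shifting the graded lift of $\RInd$, we may assume that $n(\ba)=0$. We now have a pure model.

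By Corollary~\ref{cor:ext} and Proposition~\ref{prop:formal}, the functor $\RInd$ is equivalent to extension of scalars $\Perf(\cE_{\bk})\to\Perf(\cE_k)$. The equivalence on $\cD_k$ does not depend on $\bk$, since the grading does not and pure lifts are unique. Comparing with Proposition~\ref{prop:top}, we obtain equivalences $\Phi$ and $\Phi_{\bk}$ that satisfy (2). They match simple objects as in (1) by Proposition~\ref{prop:simple}, so they are t-exact. On both sides, $\Delta_I$ and $\nabla_I$ are the projective cover and the injective hull of the simple object $I$ in the Serre subcategory with labels $\le I$. This proves (1).

Each module $M_j$ in (3) has simple socle, and $\Ext^1(L,M_j)=0$ for each of its composition factors $L$. (A Kac module of $\GL(1|1)$ is a dual Kac module for the other Borel subgroup.) By the K\"unneth formula, $M_1\boxtimes\cdots\boxtimes M_r$ is the injective hull of its simple socle in the Serre subcategory generated by its composition factors. The same is true of $\Phi M_1\boxtimes\cdots\boxtimes\Phi M_r$. So $\Phi_{\bk}$ takes the first object to the second, and (3) follows from (2).
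\end{proof}

\section{Cohomology of flag supervarieties} \label{sec:bwb}

\subsection{Statement of results}

A \textbf{word} is a product of the letters $\psi_a$, $\bar\psi_a$, and $L_a$, for $a\in\bZ$. Equivalently, it is the cohomology of a homogeneous line bundle on a flag supervariety whose graded pieces have ranks $1|0$, $0|1$, or $1|1$. The words in the $\psi_a$ and $\bar\psi_a$ alone account for all homogeneous line bundles on all complete flag supervarieties of all $\GL(m|n)$.

We first put a word $x$ in normal form. Let $x^a$ be the subword formed by the letters $\psi_a$ and $\bar\psi_a$. By Lemma~\ref{lem:moves}, at the cost of a shift we can move all letters $L_b$ to the right, and exchange any two adjacent letters of the other kinds that have different indices. If some $x^a$ has two equal consecutive letters, it follows that $x=0$. Otherwise, define the following data:
\begin{itemize}
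\item $S$ is the set of $a$ such that $x^a$ has odd length and ends with $\psi_a$.
\item $T$ is the set of $a$ such that $x^a$ has odd length and ends with $\bar\psi_a$.
\item $M_1,\dots,M_k$ is a list of $\GL(1|1)$-modules. For each $a$, it contains $\lfloor|x^a|/2\rfloor$ copies of $\Delta_a$ if $x^a$ ends with $\psi_a$, and that many copies of $\nabla_a$ if $x^a$ ends with $\bar\psi_a$. These are followed by the letters $L_b$ of $x$.
\end{itemize}
Pair off the letters of each $x^a$ starting from the right, and move the unpaired letters to the left. This gives
\begin{equation} \label{eq:normal}
  x\cong\psi_S\bar\psi_TM_1\cdots M_k[s],
\end{equation}
where $s$ is the sum of the shifts prescribed by Lemma~\ref{lem:moves}.

For disjoint finite sets $S$ and $T$, let $Z=\bZ\setminus(S\cup T)$. Define $\rho_{S,T}\colon\cS_k\to\cS_k(Z)$ by
\[
  \rho_{S,T}=i_S^!\,i_T^*\,[-k|T|],
\]
where $i_S$ and $i_T$ are the inclusions of the matrices whose rows in $S$, respectively $T$, are zero.

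\begin{theorem} \label{thm:bwb}
For each block $\cF_{S,T,k}$ of each $\GL(m|n)$ there is a t-exact equivalence $\Phi_{S,T}\colon\Db(\cF_{S,T,k})\to\cS_k(Z)$ such that the following hold:
\begin{enumerate}
\item $\Phi_{S,T}(L_I)\cong\IC_I$ for all $I$.
\item $\Phi_{S,T}(\psi_S\bar\psi_TM)\cong\rho_{S,T}\Phi(M)$, naturally in $M\in\cD_k$.
\item For every word $x$ with normal form \eqref{eq:normal}, we have
\[
  \Phi_{S,T}(x)\cong\rho_{S,T}\Av(\Phi M_1\boxtimes\cdots\boxtimes\Phi M_k)[s].
\]
In particular, the representation $\rH^j(x)$ corresponds to the $j$th perverse cohomology sheaf of the right side.
\end{enumerate}
\end{theorem}

We stress that $\Phi_{S,T}$ depends only on the block. One equivalence serves for all flag supervarieties and all weights.

Now consider an arbitrary irreducible homogeneous bundle. Its cohomology is $L_{I_1}*\cdots*L_{I_r}$, where $L_{I_j}$ is a simple module in some block $\cF_{S_j,T_j,k_j}$. By base change, $\rho_{S_j,T_j}\cB_{\bb}$ is a shift of the sheaf $\cB_{\bb}$ on the smaller matrices. So by Lemma~\ref{lem:span} there are $c_{j,\bb}\in\bQ(t)$, almost all zero, with
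\begin{equation} \label{eq:coefficients}
  [\IC_{I_j}]=\sum_{\bb}c_{j,\bb}\,[\rho_{S_j,T_j}\cB_{\bb}]
\end{equation}
in the split Grothendieck group. They can be found by comparing stalks, which are given by Kazhdan--Lusztig polynomials of Grassmannians on the left and by the cohomology of the fibers of $Y_{\bb}$ on the right.

\begin{corollary} \label{cor:irreducible}
With this notation, we have the following:
\begin{enumerate}
\item In the split Grothendieck group,
\[
  [L_{I_1}*\cdots*L_{I_r}]=\sum_{\bb_1,\dots,\bb_r}c_{1,\bb_1}\cdots c_{r,\bb_r}\,
  [\psi_{S_1}\bar\psi_{T_1}B_{\bb_1}\cdots\psi_{S_r}\bar\psi_{T_r}B_{\bb_r}].
\]
Each term on the right is a shifted word, so this formula and Theorem~\ref{thm:bwb} determine the complex $L_{I_1}*\cdots*L_{I_r}$ up to isomorphism.
\item If the cores $S_j\cup T_j$ are pairwise disjoint, then $L_{I_1}*\cdots*L_{I_r}$ is a semisimple complex.
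\end{enumerate}
\end{corollary}

\subsection{A reconstruction lemma}

Let $Z\subset\bZ$ have finite complement, and let $a\in Z$. Let $\cC$ and $\cC'$ be highest weight categories, of finite length and with enough projectives and injectives, whose posets consist of the $k$-element subsets of $Z$ and of $Z\setminus\{a\}$. Fix integers $c_I$ for $a\notin I$. We say that a functor $Q\colon\Db(\cC)\to\Db(\cC')$ \textbf{deletes $a$} if it has finite cohomological amplitude and
\[
  Q\nabla_I=0\quad\text{for }a\in I,\qquad
  Q\nabla_I\cong\nabla_I[-c_I]\ \text{ and }\ Q\Delta_I\cong\Delta_I[-c_I]\quad\text{for }a\notin I.
\]
The next lemma says that such a functor can be recovered from its source.

\begin{lemma} \label{lem:reconstruct}
Suppose that $Q_\nu\colon\Db(\cC_\nu)\to\Db(\cC'_\nu)$, for $\nu=1,2$, delete $a$ with the same integers $c_I$. Let $\Psi\colon\Db(\cC_1)\to\Db(\cC_2)$ be a t-exact equivalence that preserves the labels of simple objects. Then there is an equivalence $\Psi'\colon\Db(\cC'_1)\to\Db(\cC'_2)$ of the same kind with $\Psi'Q_1\cong Q_2\Psi$. This remains true if $\Delta$ and $\nabla$ are exchanged in the definition.
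\end{lemma}

\begin{proof}
We begin with a d\'evissage. Let $\cC_0$ be either $\cC$ or the Serre subcategory with labels $<I$. Let $E$ be an exact functor from $\Db(\cC)$ to complexes of vector spaces that kills each $\nabla_J$ in $\cC_0$, and suppose that $E(\cC_0)$ lies in degrees $\ge n$ for some $n$. For a simple object $L_J$ of $\cC_0$ we have $E(L_J)\cong E(\nabla_J/L_J)[-1]$. So $E(\cC_0)$ lies in degrees $\ge n+1$, and by induction $E(\cC_0)=0$.

Let $Q$ delete $a$, and suppose that $a\notin I$. Let $P'$ be the projective cover of $L_I$ in $\cC'$. By the d\'evissage, $\RHom(P',Q(-))$ kills all objects with labels $<I$. Hence it takes the canonical map $\Delta_I\to\nabla_I$ to an isomorphism of nonzero complexes. In particular, $Q$ does not kill that map. It follows that
\begin{equation} \label{eq:ff}
  \RHom(\Delta_I,M)\to\RHom(Q\Delta_I,QM)
\end{equation}
is a quasi-isomorphism for $M=\nabla_I$, when both sides are one-dimensional. For $M=\nabla_J$ with $J\ne I$, both sides vanish. Applying the d\'evissage to the cone, we find that \eqref{eq:ff} is a quasi-isomorphism for all $M$.

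Let $\cK\subset\Db(\cC)$ be the closure under extensions of the objects $\Delta_I[c_I]$ with $a\notin I$. By \eqref{eq:ff}, the functor $Q$ identifies $\cK$ with the category of objects of $\cC'$ that have a standard filtration, and it preserves all Ext groups between them. Among such objects, the projective ones are those with no $\Ext^1$ to any other. So $Q$ identifies
\[
  \cP=\{P\in\cK:\Ext^1(P,\cK)=0\}
\]
with the category of projective objects of $\cC'$. Consequently $\Db(\cC')$ is the category of dg modules over $\cP$ whose cohomology, summed over the indecomposable objects, is finite-dimensional. By \eqref{eq:ff} again, $Q$ becomes the functor $M\mapsto\RHom(-,M)|_{\cP}$. The labels in $\cC'$ are determined by the objects $Q\Delta_I[c_I]$.

This description involves only $\Db(\cC)$, its standard objects, and the integers $c_I$. So it is transported by $\Psi$. For the last statement, pass to opposite categories.
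\end{proof}

\subsection{Proof of Theorem~\ref{thm:bwb}}

By Theorem~\ref{thm:principal}, each $\cS_k(Z)$ is the bounded derived category of a highest weight category, with standard objects $\Delta_I$ and costandard objects $\nabla_I$. We start from $\Phi_{\emptyset,\emptyset}=\Phi$ and enlarge the core one element at a time. We first adjoin the elements of $T$ in decreasing order, and then those of $S$ in increasing order.

Suppose that $a$ is smaller than every element of $T'$. Consider the functor $M\mapsto\bar\psi_aM$ on $\Db(\cF_{\emptyset,T',k})$. It has finite cohomological amplitude. By \eqref{eq:kac} and Lemma~\ref{lem:moves}, it kills $\Delta_I$ when $a\in I$. When $a\notin I$, it takes $\Delta_I$ and $\nabla_I$ to $\Delta_I[-c_I]$ and $\nabla_I[-c_I]$ in the block $\cF_{\emptyset,T'\cup\{a\},k}$, where $c_I$ is the number of elements of $I$ smaller than $a$. By central characters, all of its values lie in that block. The functor $i_a^*[-k]$ has the same properties by Lemma~\ref{lem:row}. So Lemma~\ref{lem:reconstruct} gives an equivalence $\Phi_{\emptyset,T'\cup\{a\}}$ that intertwines the two functors.

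Next suppose that $a\notin T$ is larger than every element of $S'$. In the same way, the functor $M\mapsto\psi_aM$ on $\Db(\cF_{S',T,k})$ deletes $a$, with $c_I$ the number of elements of $I$ larger than $a$. So does $i_a^!$, and Lemma~\ref{lem:reconstruct} gives $\Phi_{S'\cup\{a\},T}$.

This proves (1) and (2). Part (3) follows from (2), \eqref{eq:normal}, and Theorem~\ref{thm:principal}(3). \qed

\begin{proof}[Proof of Corollary~\ref{cor:irreducible}]
By Theorem~\ref{thm:bwb}(2), the complex $\psi_{S_j}\bar\psi_{T_j}B_{\bb}$ corresponds to $\rho_{S_j,T_j}\cB_{\bb}$. So \eqref{eq:coefficients} gives $[L_{I_j}]=\sum_{\bb}c_{j,\bb}[\psi_{S_j}\bar\psi_{T_j}B_{\bb}]$. Since $*$ commutes with direct sums and shifts, (1) follows.

By Lemma~\ref{lem:span}, each $L_{I_j}$ is a summand of a shift of some $\psi_{S_j}\bar\psi_{T_j}B_{\bb}$. Hence $L_{I_1}*\cdots*L_{I_r}$ is a summand of a shift of one of the words in (1). If the cores are disjoint, then every $M_j$ in the normal form of this word is simple. So the word corresponds to a shift of some $\rho_{S,T}\cB_{\bb}$, which is semisimple. This proves (2).
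\end{proof}

\subsection{Examples}

\begin{example}
Let $X$ be a flag supervariety of $\GL(k|k)$ whose graded pieces have ranks $k_j|k_j$. By Theorem~\ref{thm:principal}(3), $\rR\Gamma(X,\cO_X)$ corresponds to the average of the constant sheaf. So
\[
  \rH^*(X,\cO_X)\cong\rH^*_\sing(\GL_k/\GL_{\bk},\bC),
\]
with trivial action. For two graded pieces this is a case of \cite[Theorem~1.2]{SS1}. More generally, for simple modules in principal blocks, the complex $L_{I_1}*\cdots*L_{I_r}$ is semisimple and does not depend on the order of the factors, since the same is true of $\Av(\IC_{I_1}\boxtimes\cdots\boxtimes\IC_{I_r})$.
\end{example}

\begin{example} \label{ex:lascoux}
Let $X$ be the Grassmannian of rank $h|0$ quotients of $\bC^{k|k}$. By \cite[Theorem~1.2]{SS1}, $\rH^j(X,\cO_X)$ is the $j$th linear strand in the minimal free resolution of the variety of $k\times k$ matrices of rank $\le k-h$. By the same theorem, the structure sheaf of the Grassmannian of rank $0|h$ quotients of $\bC^{k-h|k}$ has cohomology $\bC$. Hence
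\[
  \rR\Gamma(X,\cO_X)\cong\nabla_I*\bC,\qquad I=\{1-h,\dots,0\},
\]
where $\bC$ is the trivial representation of $\GL(k-h|k-h)$. Take $(p,q]=(-h,0]$, so that $\Mat$ consists of $h\times k$ matrices. Theorem~\ref{thm:principal}(3) gives the direct image of the constant sheaf from the variety of triples $(\phi,E,E')$ with $\bC^k=E\oplus E'$ and $\phi|_E$ invertible. This variety fibers over the open set $U$ of surjective matrices, with contractible fibers. Writing $\iota\colon U\to\Mat$ for the inclusion, we get
\[
  \Phi(\rR\Gamma(X,\cO_X))\cong\rR\iota_*\bC_U.
\]
Thus, for $j>0$, the $j$th linear strand corresponds under Riemann--Hilbert to the $(j+1)$st local cohomology module of $\cO_{\Mat}$ with support in the ideal of maximal minors.
\end{example}

\begin{example}
Let $X$ be the supervariety of complete flags in $\bC^{k|k+1}$ with alternating parities. Its structure sheaf gives the word $\bar\psi_1(\psi_1\bar\psi_1)^k=\bar\psi_1\nabla_1\cdots\nabla_1$. Take $(p,q]=(0,1]$. After the only row is deleted, $\Mat$ is a point. By the contraction principle, $i_1^*$ is the direct image to this point, so Theorem~\ref{thm:bwb} gives the cohomology of $\GL_k\times^{\GL_1^k}(\bC^\times)^k=\GL_k$. Therefore
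\[
  \rH^*(X,\cO_X)\cong\rH^*_\sing(\GL_k,\bC),
\]
with trivial action. So the spaces that appear are not always flag varieties.
\end{example}

\end{document}
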